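\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tRic}{\widetilde{\mathrm{Ric}}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tg}{\tilde g}
\newcommand{\tL}{\tilde\Delta}
\newcommand{\p}{\partial}

\title{The Fermat metric and the uniqueness of\\ static vacua without black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the least sectional curvature of the Fermat metric of a static vacuum $3$-manifold obeys a minimum principle, whatever the cosmological constant $\Lambda$. For compact solutions with $\Lambda>0$, other than those of de Sitter and Nariai, we deduce that a horizon of largest surface gravity is strictly stable, that is, a black hole horizon. This proves the static cosmic no-hair conjecture for cosmological horizons: de Sitter space is the only simply connected static vacuum region bounded by a single such horizon. We do not decide whether a lone black hole horizon can bound a static ball. For $\Lambda<0$, the same principle shows that the AdS soliton is the only horizon-free static vacuum with flat toroidal infinity in $3+1$ dimensions, with no assumption on convexity, mass or interior topology.
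\end{abstract}

\section{Introduction}

Let $g$ be a Riemannian metric and $f$ a positive function on a $3$-manifold $U$. The static spacetime
\begin{equation}\label{spacetime}
\R\times U,\qquad \bar g=-f^2dt^2+g,
\end{equation}
solves the vacuum equation $\Ric_{\bar g}=\Lambda\bar g$ exactly when
\begin{align}
\nabla^2f&=f\,(\Ric-\Lambda g),\label{st1}\\
\Delta f&=-\Lambda f.\label{st2}
\end{align}
The scalar curvature of $g$ is then $2\Lambda$. We scale $g$ so that $\Lambda=3\varepsilon$ with $\varepsilon\in\{-1,0,1\}$.

By a \emph{compact static triple} $(M,g,f)$ we mean a compact connected Riemannian $3$-manifold with nonempty boundary, together with a smooth solution $f$ of \eqref{st1}--\eqref{st2} which is positive in the interior and vanishes on $\p M$. This forces $\Lambda=3$. The components of $\p M$ are the \emph{horizons}. Each is totally geodesic, and on each $|\nabla f|$ is a positive constant, its \emph{surface gravity}. The classical examples are the unit hemisphere (de Sitter space), the Nariai cylinder
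\[
[0,\pi/\sqrt3\,]\times S^2,\qquad g=ds^2+\tfrac13g_{S^2},\qquad f=\sin(\sqrt3\,s),
\]
and the Schwarzschild--de Sitter spaces.

A horizon $\Sigma$ with inward unit normal $\nu$ has stability operator
\begin{equation}\label{jacobi}
L=-\Delta_\Sigma-\Ric(\nu,\nu).
\end{equation}
We call $\Sigma$ a \emph{black hole horizon} if it is strictly stable, meaning that the first eigenvalue of $L$ is positive, and a \emph{cosmological horizon} otherwise. This is the usual distinction between outer and inner horizons \cite{Hayward}, with the borderline case counted as cosmological. It gives the two horizons of Schwarzschild--de Sitter space their customary names.\footnote{A different classification, by the size of the surface gravity, is used in \cite{BM}.} Directly behind a black hole horizon there are closed trapped surfaces.

Boucher and Gibbons \cite{BG} conjectured that, once black holes are excluded, de Sitter space is the only static vacuum solution with $\Lambda>0$ which fills a ball surrounded by a regular horizon; see also \cite{BGH}. This is known as the cosmic no-hair, or cosmic baldness, conjecture. In \cite[Section 5.4]{GHP} it is phrased as uniqueness among static solutions with a single cosmological horizon, and it is shown to fail in higher dimensions. These sources do not attach a stability condition to the word ``cosmological''. The geometric literature usually asks only that $M$ be simply connected and $\p M$ connected, which also admits a ball bounded by a black hole.

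The area bound $|\p M|\le4\pi$, with equality only for the hemisphere, is due to Boucher, Gibbons and Horowitz \cite{BGH} and Shen \cite{Shen}. Ambrozio \cite{Ambrozio} showed that a counterexample must have $|\p M|<4\pi/3$. Uniqueness under further inequalities is proved in \cite{HMR,BM}. The question has stayed open even for an unstable horizon, such as that of de Sitter space itself; see \cite[Theorem G(a)]{Farias}. In this paper we prove the conjecture for all cosmological horizons. More generally, we classify the compact static triples that have no black hole horizon. The case of a ball bounded by a black hole horizon is not settled here; cf.\ Remark \ref{rem-left}.

We adopt a conformal change used by Galloway and Miao \cite{GM} in the asymptotically flat setting. They pass to the \emph{Fermat metric}
\[
\tg=f^{-2}g,
\]
which puts the zero set of $f$ at infinity. A maximum principle argument there shows that noncompact components of the zero set minimize area, and rigidity is then drawn from the stability inequality. Their argument concerns the mean curvature of $\tg$-equidistant surfaces and works in every dimension. We need something special to dimension three, and so we apply the maximum principle to the curvature of $\tg$ itself.

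Section \ref{sec-prelim} records some facts about horizons. In Section \ref{sec-fermat} we prove the minimum principle for the sectional curvature of $\tg$; cf.\ Theorem \ref{thm-max}. In Section \ref{sec-dS} we deduce that a horizon of largest surface gravity is a black hole horizon, except in the de Sitter and Nariai cases; cf.\ Theorem \ref{thm-main}. The uniqueness of de Sitter space follows, in Corollaries \ref{cor-nohair}--\ref{cor-complete}. In Section \ref{sec-AdS} we take $\Lambda<0$ and remove, in $3+1$ dimensions, the convexity hypothesis from the uniqueness theorem for the AdS soliton in \cite{GSW}; cf.\ Theorem \ref{thm-soliton}.

\section{Preliminaries}\label{sec-prelim}

Our convention is $R(X,Y)=\nabla_X\nabla_Y-\nabla_Y\nabla_X-\nabla_{[X,Y]}$. For a solution of \eqref{st1}--\eqref{st2} we set
\[
B=\Ric-2\varepsilon g,\qquad W=|\nabla f|^2+\varepsilon f^2.
\]
The tensor $B$ is trace free and divergence free, and
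\begin{equation}\label{basic}
\nabla^2f=f\,(B-\varepsilon g),\qquad dW=2f\,B(\nabla f,\cdot).
\end{equation}
Where $f>0$, this gives the identity of \cite{BGH,Shen},
\begin{equation}\label{shen}
\dv(f^{-1}\nabla W)=2f|B|^2.
\end{equation}

The first lemma is a variant of \cite[Lemma 2.1]{GM}. We state it so that it applies both at a horizon and at conformal infinity.

\begin{lma}\label{lma-bdry}
Let $\Sigma$ be a boundary component of a Riemannian $3$-manifold $(M,g)$, with inward unit normal $\nu$ and Gaussian curvature $K$. Let $h$ be a smooth function, positive in the interior and zero on $\Sigma$, such that
\[
\nabla^2h=h\,(c_1\Ric+c_2\,g)
\]
for constants $c_1\ne-1$ and $c_2$. Then
\begin{enumerate}
\item[(i)] $\Sigma$ is totally geodesic and $|\nabla h|$ is a positive constant on $\Sigma$;
\item[(ii)] with $c=(K-c_2)/(1+c_1)$, we have for $X,Y$ tangent to $\Sigma$,
\[
\Ric(X,Y)=c\,g(X,Y),\qquad \Ric(X,\nu)=0,\qquad \Ric(\nu,\nu)=2(c-K).
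\]
\end{enumerate}
\end{lma}

\begin{proof}
Along a normal geodesic $h$ is a nonzero solution of a linear second order equation, so $\kappa:=\nu(h)>0$. As $\nabla^2h=0$ on $\Sigma$, (i) follows. The Codazzi equation then gives $\Ric(X,\nu)=0$.

Put $\mathcal R(X,Y)=g(R(X,\nu)\nu,Y)$. On $\Sigma$ we have
\[
(\nabla_\nu\nabla^2h)(X,Y)=\kappa\,(c_1\Ric+c_2g)(X,Y),\qquad(\nabla_X\nabla^2h)(\nu,Y)=0.
\]
By the Ricci identity, the first expression minus the second is $-\kappa\mathcal R(X,Y)$. So $\mathcal R=-c_1\Ric-c_2g$ on $T\Sigma$. The Gauss equation gives $\Ric=Kg+\mathcal R$ on $T\Sigma$. Hence $\Ric=cg$ and $\mathcal R=(c-K)g$ there. Finally, $\Ric(\nu,\nu)$ is the trace of $\mathcal R$.
\end{proof}

Now let $\Sigma$ be a horizon of a compact static triple, with surface gravity $\kappa$, and define
\[
b=\tfrac12(K-1)\quad\text{on }\Sigma.
\]
Lemma \ref{lma-bdry}, with $c_1=1$ and $c_2=-3$, shows that along $\Sigma$,
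\begin{equation}\label{B-horizon}
B|_{T\Sigma}=b\,g,\qquad B(\nu,\cdot)|_{T\Sigma}=0,\qquad B(\nu,\nu)=-2b,
\end{equation}
and therefore
\begin{equation}\label{L-b}
L=-\Delta_\Sigma+2(b-1).
\end{equation}
If $s$ denotes the distance to $\Sigma$, then \eqref{basic} and \eqref{B-horizon} give
\begin{equation}\label{first-exp}
f=\kappa s+O(s^3),\qquad \kappa^2-W=2\kappa^2b\,s^2+O(s^3).
\end{equation}
Here and below, $O(s^k)$ stands for $s^k$ times a quantity that is smooth up to $\Sigma$. Such expansions may be differentiated.

The next lemma is a strict form of an observation in \cite[Section 2]{Ambrozio}.

\begin{lma}\label{lma-pos}
Let $\Sigma$ be a horizon of largest surface gravity in a compact static triple. Then either $(M,g)$ is the unit hemisphere, or $b>0$ everywhere on $\Sigma$.
\end{lma}

\begin{proof}
We have $W\le\kappa^2$ on $\p M$. If $W$ is constant, then $B=0$ by \eqref{shen}. In that case $\nabla^2f=-fg$, and $(M,g)$ is the unit hemisphere by the version of Obata's theorem for manifolds with boundary \cite{Reilly}.

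Otherwise $W<\kappa^2$ in the interior, by \eqref{shen} and the strong maximum principle. The function $\psi=f^2+f^3$ satisfies
\[
\dv(f^{-1}\nabla\psi)=3|\nabla f|^2-6f-9f^2,
\]
and the right side is positive on a thin collar $C$ of $\Sigma$. For small $\delta>0$ we have $W+\delta\psi\le\kappa^2$ on $\p C$, and hence on $C$. Comparing with \eqref{first-exp}, we get $2b\ge\delta$.
\end{proof}

\section{Static potentials and the curvature of the Fermat metric}\label{sec-fermat}

Throughout this section $(U,g)$ is a connected $3$-manifold without boundary, and $f$ is a positive solution of \eqref{st1}--\eqref{st2}. The sign of $\Lambda$ is arbitrary, and no completeness is required. Let $\lambda$ be the largest eigenvalue of $B$ with respect to $g$, and consider the continuous function
\begin{equation}\label{Phi}
\Phi=W+2f^2\lambda.
\end{equation}
All of our results rest on the following fact.

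\begin{thm}\label{thm-max}
At each point of $U$, the least sectional curvature of $\tg=f^{-2}g$ equals $-\Phi$. If $\Phi$ attains its supremum on $U$, then it is constant.
\end{thm}

We prepare the proof with two lemmas. For the rest of the section, $D$ and $\tL$ denote the connection and the Laplacian of $\tg$. Gradients, norms, traces and eigenvalues refer to $\tg$ unless $g$ or $\nabla$ is displayed. We put
\[
z=f^{-1},\qquad E=fB,
\]
where $E$ is regarded as a trace free symmetric $(0,2)$ tensor.

\begin{lma}\label{lma-structure}
We have
\begin{equation}\label{fermat}
\tRic=2zE-2W\tg,\qquad D^2z=zW\tg-z^2E,\qquad dW=-2E(Dz,\cdot).
\end{equation}
Moreover, $DE$ is totally symmetric, and
\begin{equation}\label{laplacians}
\tL z=3zW,\qquad \tL W=2z^2|E|^2.
\end{equation}
\end{lma}

\begin{proof}
The formulas for a conformal change of metric read
\begin{align*}
\tRic&=\Ric+f^{-1}\nabla^2f+\big(f^{-1}\Delta f-2f^{-2}|\nabla f|_g^2\big)g,\\
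D^2z&=-f^{-2}\nabla^2f+f^{-3}|\nabla f|_g^2\,g,
\end{align*}
and $Dz=-\nabla f$ as vector fields. Inserting \eqref{st2} and \eqref{basic} yields \eqref{fermat}.

The Schouten tensor of $\tg$ is $P=2zE-\frac12W\tg$, and in dimension three it determines the curvature. In an orthonormal frame, the Ricci identity and the formula for $dW$ give
\begin{align*}
D_iD_jD_kz-D_jD_iD_kz&=P_{jl}z_l\delta_{ik}-P_{il}z_l\delta_{jk}+z_jP_{ik}-z_iP_{jk}\\
&=(zW)_i\delta_{jk}-(zW)_j\delta_{ik}-2z\,(z_iE_{jk}-z_jE_{ik}).
\end{align*}
Computing the left side from the formula for $D^2z$, we find the same expression plus the term $-z^2(D_iE_{jk}-D_jE_{ik})$. So this term vanishes, and $DE$ is totally symmetric. Being trace free, $E$ is then divergence free. The trace of the second equation in \eqref{fermat} and the divergence of the third now give \eqref{laplacians}.
\end{proof}

By \eqref{fermat}, $\tg$ has scalar curvature $-6W$ and Einstein tensor
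\begin{equation}\label{G}
G=W\tg+2zE.
\end{equation}
The plane orthogonal to a unit vector $v$ has sectional curvature $-G(v,v)$. If $\mu_1\le\mu_2\le\mu_3$ are the eigenvalues of $E$, then $\mu_3=f^3\lambda$, and so the largest eigenvalue of $G$ is $W+2z\mu_3=\Phi$. This proves the first assertion of Theorem \ref{thm-max}.

\begin{lma}\label{lma-support}
For each $p\in U$ there is a smooth function $\phi$, defined near $p$, such that $\phi\le\Phi$, $\phi(p)=\Phi(p)$, and
\begin{equation}\label{support}
\tL\phi\ge4z^2(\mu_3-\mu_1)(\mu_3-\mu_2)-\frac{2|Dz|}{z}\,|D\phi|\qquad\text{at }p.
\end{equation}
\end{lma}

\begin{proof}
Let $e_1,e_2,e_3$ be an orthonormal basis at $p$ of eigenvectors of $E$ for $\mu_1,\mu_2,\mu_3$. The eigenvalues need not be distinct. Write $v=e_3$, $\mu=\mu_3$, and
\[
Dz=av+N,\qquad N\perp v.
\]
We also abbreviate
\[
\omega(X)=(D_XE)(v,v),\qquad Q=\mu|N|^2-E(N,N).
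\]
Since $N\perp v$, there is a unit vector field $Y$ near $p$ with
\begin{equation}\label{Y}
Y=v,\qquad D_XY=-z^{-1}\tg(X,v)\,N\qquad\text{at }p.
\end{equation}
(Take any field with this $1$-jet and normalize it.) Let $\phi=G(Y,Y)$. Then $\phi\le\Phi$, with equality at $p$. All formulas below are evaluated at $p$.

We have $\phi-\Phi(p)=(G-\Phi(p)\tg)(Y,Y)$, and $v$ lies in the kernel of $G-\Phi(p)\tg$ at $p$. Hence the second derivatives of $Y$ do not contribute, and \eqref{Y} gives
\begin{align}
D_X\phi&=(D_XG)(v,v),\label{dphi}\\
\tL\phi&=(\tL G)(v,v)-\frac4z\,(D_vG)(N,v)+\frac2{z^2}\,(G-\Phi\tg)(N,N).\label{Lphi}
\end{align}
By \eqref{fermat} and \eqref{G},
\[
D_XG=-2E(Dz,X)\,\tg+2X(z)\,E+2z\,D_XE.
\]
Since $E(N,v)=0$, it follows from \eqref{dphi} that
\begin{equation}\label{dphi2}
D_v\phi=2z\,\omega(v),\qquad D_N\phi=2z\,\omega(N)+2Q.
\end{equation}
Using also the symmetry of $DE$, we get
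\begin{equation}\label{cross}
(D_vG)(N,v)=2z\,\omega(N),\qquad (G-\Phi\tg)(N,N)=-2zQ.
\end{equation}

It remains to compute $(\tL G)(v,v)$. As $E$ is trace free and $DE$ is totally symmetric, commuting derivatives gives Simons' identity
\[
(\tL E)(v,v)=\tilde K_{13}(\mu-\mu_1)+\tilde K_{23}(\mu-\mu_2).
\]
Here $\tilde K_{13}=-W-2z\mu_2$ and $\tilde K_{23}=-W-2z\mu_1$ are the sectional curvatures of the planes $e_1\wedge e_3$ and $e_2\wedge e_3$. With $\mu_1+\mu_2=-\mu$, we obtain
\[
(\tL E)(v,v)=-3W\mu+2z(\mu^2+2\mu_1\mu_2),\qquad |E|^2=2\mu^2-2\mu_1\mu_2.
\]
Together with \eqref{laplacians}, these imply
\begin{align}
(\tL G)(v,v)&=\tL W+2\mu\,\tL z+2z\,(\tL E)(v,v)+4\,\omega(Dz)\notag\\
&=4z^2(2\mu^2+\mu_1\mu_2)+4a\,\omega(v)+4\,\omega(N).\label{LG}
\end{align}
Note that $2\mu^2+\mu_1\mu_2=(\mu-\mu_1)(\mu-\mu_2)$. We substitute \eqref{cross} and \eqref{LG} in \eqref{Lphi}, and then use \eqref{dphi2}:
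\begin{align*}
\tL\phi&=4z^2(\mu-\mu_1)(\mu-\mu_2)+4a\,\omega(v)-4\,\omega(N)-\frac{4Q}z\\
&=4z^2(\mu-\mu_1)(\mu-\mu_2)+\frac2z\,\tg(av-N,D\phi).
\end{align*}
Since $|av-N|=|Dz|$, this proves \eqref{support}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-max}]
The first term on the right of \eqref{support} is nonnegative, so the theorem is an instance of Calabi's form of the Hopf maximum principle \cite{Calabi}. We include the argument.

Suppose $\Phi$ attains its supremum $m$ and is not constant. Since $U$ is connected, there is a small closed geodesic ball, of radius $r$ say, which meets $\{\Phi=m\}$ in just one point $p$, lying on its boundary. Let $d$ be the distance to its center. Let $V$ be a closed ball about $p$, so small that $d$ is smooth on $V$, and put $C_0=\max_V2|Dz|/z$. For large $A$, the function $\chi=e^{-Ad}-e^{-Ar}$ satisfies $\tL\chi>C_0|D\chi|$ on $V$.

On the compact set $\p V\cap\{d\le r\}$ we have $\Phi<m$, and on the rest of $\p V$ we have $\chi<0$. So for small $\delta>0$, the function $\Phi+\delta\chi$ is less than $m$ on $\p V$ and equal to $m$ at $p$. It therefore has a maximum at an interior point $p'$ of $V$. If $\phi$ is the function given by Lemma \ref{lma-support} at $p'$, then $\phi+\delta\chi$ also has a local maximum there. Thus, at $p'$, we have $D\phi=-\delta D\chi$ and
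\[
0\ge\tL\phi+\delta\tL\chi\ge\delta\big(\tL\chi-C_0|D\chi|\big)>0,
\]
which is absurd.
\end{proof}

\begin{remark}
That the \emph{scalar} curvature of $\tg$ obeys a minimum principle is classical, and is the content of \eqref{shen}. The symmetry of $DE$ is the static form of the conformal covariance of the Bianchi identity for the Weyl tensor of an Einstein $4$-manifold; cf.\ \cite{Derdzinski}. The device of prescribing the first derivative of the test vector in a tensor maximum principle, as in \eqref{Y}, is taken from Andrews \cite{Andrews}. One may compare Theorem \ref{thm-max} with the preservation of nonnegative sectional curvature by the three-dimensional Ricci flow \cite{Hamilton}.
\end{remark}

\begin{remark}
In Schwarzschild--de Sitter space, where $f^2=1-r^2-2m/r$, one finds $d\Phi/dr=-6mf^2/r^4$. So $\Phi$ decreases from the squared surface gravity of the black hole to that of the cosmological horizon.
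\end{remark}

\section{Stability of horizons and rigidity of de Sitter space}\label{sec-dS}

We return to a compact static triple $(M,g,f)$, and let $\kappa$ be the largest of its surface gravities. The function $\Phi$ is continuous on $M$ and equals $|\nabla f|^2$ on $\p M$. By Theorem \ref{thm-max}, $\Phi\le\kappa^2$ on $M$. Equivalently,
\begin{equation}\label{T}
T:=(\kappa^2-W)\,g-2f^2B\ \ge\ 0.
\end{equation}
Expanding this inequality to fourth order at a horizon leads to our main result.

\begin{thm}\label{thm-main}
Let $(M,g,f)$ be a compact static triple, and let $\Sigma$ be a horizon of largest surface gravity. Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] $(M,g)$ is the unit hemisphere.
\item[(ii)] $(M,g)$ is isometrically covered by the Nariai cylinder.
\item[(iii)] $\Sigma$ is strictly stable.
\end{enumerate}
In cases \textup{(ii)} and \textup{(iii)}, the Gaussian curvature of $\Sigma$ satisfies
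\[
K>1\qquad\text{and}\qquad L\big((K-1)^{-1/3}\big)\ge0.
\]
\end{thm}

\begin{proof}
The first eigenvalue of $L$ is $-2$ in case (i) and $0$ in case (ii), so the three cases exclude one another. Assume that (i) fails. Then $b>0$ on $\Sigma$ by Lemma \ref{lma-pos}.

We first show that $w=b^{-1/3}$ satisfies $Lw\ge0$. Extend $\nu$ as $\p_s$. Let $\Sigma_s$ be the surface at distance $s$ from $\Sigma$, with second fundamental form $A=\nabla\nu$ and mean curvature $H$. Then
\[
A=O(s),\qquad H=-s\,\Ric(\nu,\nu)+O(s^2)=2(b-1)s+O(s^2).
\]
Put $u=B(\nu,\nu)$, and let $\beta$ be the restriction of $B(\nu,\cdot)$ to $\Sigma_s$. By \eqref{B-horizon}, the tangential part of the equation $\dv B=0$ at $s=0$ reads $\p_s\beta+db=0$. Hence
\begin{equation}\label{beta}
\beta=-s\,db+O(s^2).
\end{equation}
The normal part of $\dv B=0$ is
\[
\p_su+\dv_{\Sigma_s}\beta+Hu-\langle A,B|_{T\Sigma_s}\rangle=0.
\]
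By \eqref{B-horizon}, the last two terms add up to $-3bH+O(s^2)$. Therefore
\begin{equation}\label{du}
\p_su=Js+O(s^2),\qquad\text{where}\quad J=\Delta_\Sigma b+6b(b-1).
\end{equation}
By \eqref{first-exp}, the part of $\nabla f$ tangent to $\Sigma_s$ is $O(s^3)$. So \eqref{basic} and \eqref{beta} give $\p_sW=u\,\p_s(f^2)+O(s^5)$, and then
\[
\p_s(\kappa^2-W+f^2u)=f^2\p_su+O(s^5)=\kappa^2Js^3+O(s^4).
\]
Integrating from $s=0$, we obtain
\begin{equation}\label{fourth}
\kappa^2-W+f^2u=\tfrac14\kappa^2Js^4+O(s^5).
\end{equation}

Fix a point of $\Sigma$ and an orthonormal basis $e_1,e_2$ of $T\Sigma$ there. Write $b_i=db(e_i)$, and extend $e_1,e_2$ by parallel transport along the normal geodesic. Since $B(e_1,e_1)+B(e_2,e_2)=-u$, equations \eqref{beta} and \eqref{fourth} give
\begin{align*}
T(e_1,e_1)+T(e_2,e_2)&=2(\kappa^2-W+f^2u)=\tfrac12\kappa^2Js^4+O(s^5),\\
T(e_i,\nu)&=-2f^2\beta(e_i)=2\kappa^2b_i\,s^3+O(s^4),\\
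T(\nu,\nu)&=-3f^2u+O(s^4)=6\kappa^2b\,s^2+O(s^3).
\end{align*}
We test \eqref{T} on the vectors $X_i=e_i-\dfrac{s\,b_i}{3b}\,\nu$ and find
\[
0\le T(X_1,X_1)+T(X_2,X_2)=\frac{\kappa^2s^4}{2}\Big(J-\frac43\,\frac{|\nabla_\Sigma b|^2}{b}\Big)+O(s^5).
\]
Thus the expression in parentheses is nonnegative. On the other hand, a direct computation from \eqref{L-b} shows that
\begin{equation}\label{Lw}
Lw=\frac13\,b^{-4/3}\Big(J-\frac43\,\frac{|\nabla_\Sigma b|^2}{b}\Big).
\end{equation}
Hence $Lw\ge0$.

Let $\eta>0$ be a first eigenfunction of $L$, with eigenvalue $\lambda_1$. Then $\lambda_1\int_\Sigma\eta w=\int_\Sigma\eta\,Lw$. If $Lw\not\equiv0$, we conclude that $\lambda_1>0$, which is (iii).

Suppose from now on that $Lw\equiv0$. We claim that $b\equiv1$. We have
\[
\Delta_\Sigma w=2w^{-2}-2w,\qquad K=1+2w^{-3}.
\]
The trace free part of the Hessian of $w$ has divergence $\frac12d\Delta_\Sigma w+K\,dw$, and this vanishes by the two equations above. Pairing with $\nabla_\Sigma w$ and integrating by parts, we see that the trace free Hessian is zero. So $\nabla_\Sigma w$ is a conformal vector field. The Kazdan--Warner identity \cite{KW,BE} states that $\int X(K)=0$ for every conformal vector field $X$ on a closed surface. Hence
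\[
0=\int_\Sigma\langle\nabla_\Sigma K,\nabla_\Sigma w\rangle=-6\int_\Sigma w^{-4}|\nabla_\Sigma w|^2.
\]
Thus $w$ is constant, and $Lw=0$ gives $b\equiv1$, that is, $K\equiv3$.

Next we show that $g$ is a product near $\Sigma$. Let $C$ be the component of $\{f\le\delta\}$ containing $\Sigma$, with $\delta$ so small that the gradient lines of $f$ identify $C$ with $[0,\delta]\times\Sigma$. By \eqref{first-exp}, the function
\[
q=\frac{\kappa^2-W}{2f^2}
\]
is smooth on $C$ and equals $1$ on $\Sigma$. Inequality \eqref{T} says that $B\le qg$. Since $B$ is trace free, this implies
\[
q\ge0,\qquad B\ge-2qg,\qquad |B|^2\le6q^2,
\]
and the last inequality is strict unless $B$ has eigenvalues $q,q,-2q$. From \eqref{basic},
\begin{equation}\label{dq}
f\,dq=-(B+2qg)(\nabla f,\cdot).
\end{equation}
Hence $\langle\nabla q,\nabla f\rangle\le0$, and so $q\le1$ on $C$. Multiplying \eqref{dq} by $f^2$ and taking the divergence, we get
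\[
\dv(f^3\nabla q)=f^3\big(6q-|B|^2\big)\ge6f^3q(1-q)\ge0.
\]
The integral of the left side over $C$ is the flux of $f^3\nabla q$ through $\{f=\delta\}$, which is nonpositive. It follows that $q\equiv1$ and $|B|^2\equiv6$ on $C$. So $B$ has eigenvalues $1,1,-2$, and by \eqref{dq} the unit vector $n=\nabla f/|\nabla f|$ belongs to the eigenvalue $-2$. Now \eqref{basic} reads $\nabla^2f=-3f\,n^\flat\otimes n^\flat$, which shows that $n$ is parallel. In particular, on $C$,
\begin{equation}\label{parallel}
\nabla\Ric=0,\qquad \Ric(\nabla f,\cdot)=0,
\end{equation}
and $\Ric$ has eigenvalues $0,3,3$.

In the interior of $M$, equations \eqref{st1}--\eqref{st2} form an elliptic system in harmonic coordinates, so $g$ and $f$ are real analytic; cf.\ \cite{Chrusciel}. Therefore \eqref{parallel} holds on all of $M$, and the kernel of $\Ric$ is a parallel line field. The normal geodesics from $\Sigma$ are tangent to it, and along them $f''=-3f$. So they stay in the interior until $s=\pi/\sqrt3$, when they meet $\p M$ orthogonally. The normal exponential map is then a local isometry from the product $[0,\pi/\sqrt3\,]\times\Sigma$ to $M$ which takes boundary to boundary. Such a map is a covering. As $K\equiv3$, this is (ii).
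\end{proof}

The cosmic no-hair theorem can now be read off.

\begin{cor}\label{cor-nohair}
A compact static triple with no black hole horizon is the unit hemisphere or is covered by the Nariai cylinder. In particular, $(M,g)$ is the unit hemisphere in each of the following cases:
\begin{enumerate}
\item[(a)] $M$ is simply connected and $\p M$ is a single cosmological horizon;
\item[(b)] $\p M$ is connected and unstable.
\end{enumerate}
\end{cor}

\begin{proof}
Case (iii) of Theorem \ref{thm-main} is excluded by hypothesis. In case (ii) the horizons are stable, and there are two of them if $M$ is simply connected.
\end{proof}

The hypothesis on stability can be traded for other ways of saying that there is no black hole. One is to ask that $\p M$ be the only horizon even when apparent horizons are counted.

\begin{cor}\label{cor-minimal}
Let $(M,g,f)$ be a compact static triple with connected boundary. If the interior of $M$ contains no closed embedded minimal surface, then $(M,g)$ is the unit hemisphere.
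\end{cor}

\begin{proof}
In case (ii) of Theorem \ref{thm-main}, the maximum set of $f$ is such a surface. In case (iii), choose $\eta>0$ with $L\eta>0$. For small $\tau>0$, the graphs $\{s=\tau\eta\}$ foliate a collar of $\p M$, and their mean curvature vectors are nonzero and point toward $\p M$. By a theorem of Song \cite[Theorem 10]{Song}, a compact $3$-manifold whose boundary is minimal and has such a collar contains a closed embedded minimal surface in its interior.
\end{proof}

Another way is to ask that no singularity lie behind the horizons. This needs no assumption on their number or on the topology of $M$.

\begin{cor}\label{cor-complete}
Let $(M,g,f)$ be a compact static triple with interior $U$. Suppose that the spacetime \eqref{spacetime} is an open subset of a connected globally hyperbolic spacetime $\mathcal N$, and that the inclusion of $\{0\}\times U$ extends to a smooth embedding of $M$ in a spacelike Cauchy surface $S$. If $\mathcal N$ satisfies the null energy condition and is future null geodesically complete, then $(M,g)$ is the unit hemisphere or is covered by the Nariai cylinder.
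\end{cor}

\begin{proof}
If not, Theorem \ref{thm-main} gives a horizon $\Sigma$ and a function $\eta>0$ with $L\eta>0$. Let $e_0$ be the future unit normal of $S$, and let $\theta_\pm$ be the null expansions in the directions $\ell_\pm=e_0\pm\nu$. Both $M$ and $\Sigma$ are totally geodesic in $\mathcal N$. So $\theta_\pm=0$ on $\Sigma$, and the first variation of $\theta_\pm$ is linear in the variation field. Its value on $\eta\nu$ is $\pm L\eta$. By the Raychaudhuri equation, its value on $\eta\ell_\pm$ is nonpositive. Its value on $\eta e_0=\eta\ell_\pm\mp\eta\nu$ is therefore at most $-L\eta<0$. Thus $\Sigma'=\exp(\tau\eta e_0)$ is a closed trapped surface in the future of $\Sigma$, for small $\tau>0$.

We now argue as Penrose does \cite{Penrose}. By completeness and the null energy condition, the achronal boundary $\p J^+(\Sigma')$ is a nonempty compact topological hypersurface. A worldline $\sigma=\R\times\{x\}$, with $x\in U$, has infinite length in both directions, so it is inextendible and closed in $\mathcal N$. Choose a timelike vector field on $\mathcal N$ having $\sigma$ as an integral curve. Projection along this field maps $\p J^+(\Sigma')$ continuously and injectively to $S$. The image is open by invariance of domain, and compact, so it is all of $S$. Hence $\sigma$ contains a point $p\in J^+(\Sigma)$.

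Take an inextendible causal curve through $p$ and a point of $\Sigma$. The Fermat metric is complete, because $|\nabla f|$ is bounded; cf.\ \cite[Lemma 3.2]{GM}. So $\{0\}\times U$ is a Cauchy surface for \eqref{spacetime}, and our curve must meet it. The curve then meets $S$ twice, which is impossible.
\end{proof}

\begin{remark}
Outside cases (i) and (ii), Theorem \ref{thm-main} says that every cosmological horizon has strictly smaller surface gravity than some black hole horizon. So static vacuum black holes can never all be in thermal equilibrium with a cosmological horizon. Testing $L$ on constants also gives $|\Sigma|<4\pi/3$ for a horizon of largest surface gravity. When $\p M$ is connected, this recovers Ambrozio's bound \cite[Theorem D]{Ambrozio}, which he obtained by adapting Gursky's estimate \cite{Gursky} for Einstein $4$-manifolds. The cube root of the Weyl curvature, which appears here as $1/w$, is familiar from that subject; cf.\ \cite{Derdzinski}.
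\end{remark}

\begin{remark}
The restriction to dimension three is essential. The product of the unit hemisphere $S^2_+$ with a round $2$-sphere of curvature $2$ is static and simply connected, and its boundary is connected and unstable; see \cite{CDPR}. Non-round examples on higher dimensional balls are given in \cite{GHP}.
\end{remark}

\begin{remark}\label{rem-left}
We have not proved the purely topological form of the conjecture, which assumes only that $M$ is simply connected and $\p M$ is connected. Rocha de Farias \cite[Theorem G]{Farias} divides that problem into an unstable case and a stable case. Corollary \ref{cor-nohair} settles the first, together with the borderline of the second. What remains is the possibility of a ball with strictly stable boundary, that is, a closed static universe with one black hole and no cosmological horizon. Such universes exist when more black holes are allowed. Indeed, the examples of Ozuch \cite{Ozuch} have three or more horizons of equal surface gravity, and by Theorem \ref{thm-main} all of these are strictly stable.
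\end{remark}

\section{Rigidity of the AdS soliton}\label{sec-AdS}

We now let $\Lambda=-3$. Let $M$ be a compact connected $3$-manifold with nonempty boundary, and let $(g,f)$ solve \eqref{st1}--\eqref{st2} on its interior, with $f>0$. As in \cite{GSW}, the solution is called \emph{conformally compactifiable} if $\tg$ extends to a smooth metric on $M$ and $z=f^{-1}$ extends to a smooth function vanishing on $\p M$. Thus there are no horizons, and $\p M$ represents infinity. We give $\p M$ the metric induced by $\tg$.

The AdS soliton of Horowitz and Myers \cite{HM} is
\begin{equation}\label{soliton}
g=\frac{dr^2}{r^2-r_0^3/r}+\Big(r^2-\frac{r_0^3}{r}\Big)d\varphi^2+r^2dy^2,\qquad f=r,
\end{equation}
where $r\ge r_0>0$, $y\in\R$, and $\varphi$ has period $4\pi/(3r_0)$. Its quotient by a map
\begin{equation}\label{deck}
(\varphi,y)\mapsto(\varphi+\varphi_0,\,y+y_0),\qquad y_0>0,
\end{equation}
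is conformally compactifiable, with a flat torus at infinity.

\begin{thm}\label{thm-soliton}
Let $(M,g,f)$ be conformally compactifiable, and let $K$ be the Gaussian curvature of $\p M$. Then all sectional curvatures of $\tg$ are at least $\min_{\p M}K$. If $\p M$ is a flat torus, then $(g,f)$ is a quotient of \eqref{soliton} by a map of the form \eqref{deck}.
\end{thm}

\begin{proof}
We use the notation of Section \ref{sec-fermat}. By \eqref{fermat},
\begin{equation}\label{hess-z}
D^2z=-\tfrac12z\,\tRic.
\end{equation}
Lemma \ref{lma-bdry}, with $c_1=-\frac12$ and $c_2=0$, shows that $\p M$ is totally geodesic for $\tg$ and that $\tRic=2K\tg$ along it. So at a boundary point every sectional curvature equals $K$. The first assertion now follows from Theorem \ref{thm-max}.

Let $\p M$ be a flat torus, so that $\tRic\ge0$. Since $\chi(M)=\frac12\chi(\p M)=0$, the first Betti number of $M$ is positive. By Hodge theory, there is a nonzero closed and coclosed $1$-form $\alpha$ with vanishing normal component on $\p M$. As $\p M$ is totally geodesic, Bochner's formula gives
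\[
\int_M\big(|D\alpha|^2+\tRic(\alpha,\alpha)\big)=0.
\]
Hence $(M,\tg)$ carries a parallel unit vector field $Y$ tangent to $\p M$. By \eqref{hess-z}, $Y(z)$ is constant. It vanishes on $\p M$, so $Y(z)=0$.

Since $Y$ is parallel and $\tg$ has scalar curvature $-6W$, we have $\tRic=-3W(\tg-Y^\flat\otimes Y^\flat)$. The first and third equations in \eqref{fermat} then give $z\,dW=W\,dz$. So $W=-r_0^3z$ for some real constant $r_0$. The definition of $W$ and \eqref{hess-z} now yield
\begin{equation}\label{ode}
|Dz|^2=1-r_0^3z^3,\qquad D^2z=-\tfrac32r_0^3z^2\,(\tg-Y^\flat\otimes Y^\flat).
\end{equation}
Evaluating at a maximum of $z$, we see that $r_0>0$ and $\max z=1/r_0$.

The flow of $Y$ splits the universal cover of $M$ as a product $\R\times F$, with $Y=\p_y$. Here $F$ is a connected complete surface with boundary, and $z$ is a function on $F$. By \eqref{ode}, every critical point of $z$ on $F$ is a nondegenerate maximum, and every ascending gradient line is a geodesic which reaches such a point after finite length. The basins of these points are open and cover $F$, so there is only one critical point $o$. It follows that $F$ is a geodesic disk about $o$. In polar coordinates $(\rho,\theta)$ we have $z=z(\rho)$, where
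\[
z''=-\tfrac32r_0^3z^2,\qquad z(0)=1/r_0,\qquad z'(0)=0.
\]
Write the metric of $F$ as $d\rho^2+j^2d\theta^2$. The angular component of \eqref{ode} is $z'\,\p_\rho j=z''j$, and so $j=z'(\rho)/z''(0)$. With $\varphi=2\theta/(3r_0)$, this gives
\[
\tg=\frac{dz^2}{1-r_0^3z^3}+(1-r_0^3z^3)\,d\varphi^2+dy^2.
\]
Setting $r=1/z$, we find that $g=r^2\tg$ is the metric \eqref{soliton}.

The deck transformations preserve $Y$ and $z$. Each is therefore a translation in $y$ combined with an isometry of $F$ fixing $o$. They act freely, discretely and cocompactly on $\R\times\{o\}$, and so form an infinite cyclic group. As $\p M$ is a torus, the generator acts on $F$ by a rotation rather than a reflection. It is thus of the form \eqref{deck}.
\end{proof}

\begin{remark}
Galloway, Surya and Woolgar \cite[Theorem IV.1]{GSW} proved uniqueness of the soliton in all dimensions by splitting the Fermat metric, and the last part of our proof parallels theirs. They assume negative mass, a topological condition, and a convexity condition on the level sets of $f$ near infinity. Woolgar \cite[Section 4]{Woolgar} singles out the asymptotic assumption as one that might exclude other solutions. Theorem \ref{thm-soliton} shows that in $3+1$ dimensions it does not.

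For solid tori, uniqueness without convexity is also stated in \cite[Proposition 3.6]{ACD}. The uniqueness statements of that paper draw on results of Anderson about conformally compact Einstein $4$-manifolds, whose range of validity is in question; see \cite[Section 1.1]{HW}. The proof above does not use them.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{Ambrozio} L. Ambrozio, \emph{On static three-manifolds with positive scalar curvature}, J. Differential Geom. \textbf{107} (2017), 1--45.

\bibitem{ACD} M. T. Anderson, P. T. Chru\'sciel and E. Delay, \emph{Non-trivial, static, geodesically complete, vacuum space-times with a negative cosmological constant}, J. High Energy Phys. (2002), no. 10, 063.

\bibitem{Andrews} B. Andrews, \emph{Pinching estimates and motion of hypersurfaces by curvature functions}, J. Reine Angew. Math. \textbf{608} (2007), 17--33.

\bibitem{BM} S. Borghini and L. Mazzieri, \emph{On the mass of static metrics with positive cosmological constant: I}, Classical Quantum Gravity \textbf{35} (2018), 125001; \emph{II}, arXiv:1711.07024.

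\bibitem{BG} W. Boucher and G. W. Gibbons, \emph{Cosmic baldness}, in: The Very Early Universe, Cambridge Univ. Press, 1983; arXiv:1109.3535.

\bibitem{BGH} W. Boucher, G. W. Gibbons and G. T. Horowitz, \emph{Uniqueness theorem for anti-de Sitter spacetime}, Phys. Rev. D \textbf{30} (1984), 2447--2451.

\bibitem{BE} J.-P. Bourguignon and J.-P. Ezin, \emph{Scalar curvature functions in a conformal class of metrics and conformal transformations}, Trans. Amer. Math. Soc. \textbf{301} (1987), 723--736.

\bibitem{Calabi} E. Calabi, \emph{An extension of E. Hopf's maximum principle with an application to Riemannian geometry}, Duke Math. J. \textbf{25} (1958), 45--56.

\bibitem{Chrusciel} P. T. Chru\'sciel, \emph{On analyticity of static vacuum metrics at non-degenerate horizons}, Acta Phys. Polon. B \textbf{36} (2005), 17--26.

\bibitem{CDPR} J. Costa, R. Di\'ogenes, N. Pinheiro and E. Ribeiro Jr., \emph{Geometry of static perfect fluid space-time}, Classical Quantum Gravity \textbf{40} (2023), 205012.

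\bibitem{Derdzinski} A. Derdzi\'nski, \emph{Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. \textbf{49} (1983), 405--433.

\bibitem{GM} G. J. Galloway and P. Miao, \emph{Variational and rigidity properties of static potentials}, Comm. Anal. Geom. \textbf{25} (2017), 163--183.

\bibitem{GSW} G. J. Galloway, S. Surya and E. Woolgar, \emph{On the geometry and mass of static, asymptotically AdS spacetimes, and the uniqueness of the AdS soliton}, Comm. Math. Phys. \textbf{241} (2003), 1--25.

\bibitem{GHP} G. W. Gibbons, S. A. Hartnoll and C. N. Pope, \emph{Bohm and Einstein--Sasaki metrics, black holes, and cosmological event horizons}, Phys. Rev. D \textbf{67} (2003), 084024; arXiv:hep-th/0208031.

\bibitem{Gursky} M. J. Gursky, \emph{Four-manifolds with $\delta W^+=0$ and Einstein constants of the sphere}, Math. Ann. \textbf{318} (2000), 417--431.

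\bibitem{Hamilton} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982), 255--306.

\bibitem{HW} B. Harvie and Y.-K. Wang, \emph{On the geometry and uniqueness of asymptotically locally hyperbolic static vacuum black holes}, arXiv:2509.18026.

\bibitem{Hayward} S. A. Hayward, \emph{General laws of black-hole dynamics}, Phys. Rev. D \textbf{49} (1994), 6467--6474.

\bibitem{HMR} O. Hijazi, S. Montiel and S. Raulot, \emph{Uniqueness of the de Sitter spacetime among static vacua with positive cosmological constant}, arXiv:1502.04090.

\bibitem{HM} G. T. Horowitz and R. C. Myers, \emph{The AdS/CFT correspondence and a new positive energy conjecture for general relativity}, Phys. Rev. D \textbf{59} (1998), 026005.

\bibitem{KW} J. L. Kazdan and F. W. Warner, \emph{Curvature functions for compact $2$-manifolds}, Ann. of Math. \textbf{99} (1974), 14--47.

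\bibitem{Ozuch} T. Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem{Penrose} R. Penrose, \emph{Gravitational collapse and space-time singularities}, Phys. Rev. Lett. \textbf{14} (1965), 57--59.

\bibitem{Reilly} R. C. Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. \textbf{26} (1977), 459--472.

\bibitem{Farias} R. Rocha de Farias, \emph{Area-minimizing surfaces and the rigidity of three-dimensional electrostatic systems}, arXiv:2611.32478.

\bibitem{Shen} Y. Shen, \emph{A note on Fischer--Marsden's conjecture}, Proc. Amer. Math. Soc. \textbf{125} (1997), 901--905.

\bibitem{Song} A. Song, \emph{Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. \textbf{197} (2023), 859--895.

\bibitem{Woolgar} E. Woolgar, \emph{The rigid Horowitz--Myers conjecture}, J. High Energy Phys. (2017), no. 3, 104; arXiv:1602.06197.

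\end{thebibliography}

\end{document}
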